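\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[titletoc,title]{appendix}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\Ho}{\mathcal C}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\av}[1]{\left\langle#1\right\rangle}

\title{Supercritical internal solitary waves with weak interfacial tension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study steady two-dimensional gravity-capillary waves on the interface between two irrotational fluids in a channel. A solitary wave which travels faster than linear long waves is in resonance with a short capillary wave, and the solutions previously constructed in this regime have ripples at infinity. We prove that, for every density ratio, the Euler equations nevertheless have exponentially decaying solitary waves at supercritical speeds. Such waves exist for arbitrarily weak interfacial tension, with amplitude comparable to the depth and with arbitrarily steep flanks. When the depth ratio is nearly critical they exist across the whole range of weak interfacial tension. In both cases, apart from isolated parameter values, one and the same pair of fluid layers carries infinitely many of them. Each wave consists of two bores with a train of ripples trapped between them. The proof requires that a single bore really does radiate. We obtain this by analytic continuation to the critical Bond number, without computing exponentially small terms.
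\end{abstract}

\section{Introduction}
\subsection{Internal waves}
Two ideal fluids with densities $0<\rho_1<\rho_2$ fill a horizontal channel, the lighter one on top. At rest they have depths $h_1$ and $h_2$, and their interface has tension $\sigma$. For a wave of speed $c$ we use $h_1$ and $c$ as units and put, as in \cite{N},
\[
\rho=\frac{\rho_1}{\rho_2},\qquad h=\frac{h_2}{h_1},\qquad
\alpha=\frac{gh_1(1-\rho)}{c^2},\qquad \beta=\frac{\sigma}{h_1\rho_2c^2}.
\]
In the frame of the wave, the interface $y=\eta(x)$ and the stream functions satisfy
\begin{align}
&\Delta\psi_1=0\ \text{ for }\eta<y<1,\qquad \Delta\psi_2=0\ \text{ for }-h<y<\eta,\label{e1}\\
&\psi_1=1\ \text{ on }y=1,\qquad \psi_2=-h\ \text{ on }y=-h,\qquad \psi_1=\psi_2=0\ \text{ on }y=\eta,\label{e2}\\
&\frac\rho2\big(|\nabla\psi_1|^2-1\big)-\frac12\big(|\nabla\psi_2|^2-1\big)-\alpha\eta
+\beta\bigg(\frac{\eta_x}{\sqrt{1+\eta_x^2}}\bigg)_x=0\quad\text{on }y=\eta.\label{e3}
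\end{align}
We fix $\rho\in(0,1)$ throughout. The fluids determine $h$ and the Bond number
\[
B=\frac\beta\alpha=\frac{\sigma}{(\rho_2-\rho_1)gh_1^2},
\]
while $\alpha$ measures the speed. A solitary wave is a solution with $\eta\not\equiv0$ and $\eta\to0$ as $|x|\to\infty$. Let
\[
\alpha_0=\rho+\frac1h,\qquad \beta_0=\frac{\rho+h}{3}.
\]
The speed is \emph{supercritical} if $\alpha<\alpha_0$, and the tension is \emph{weak} if $\beta<\beta_0$. This is the regime of long internal solitary waves in the laboratory, where $B$ is usually very small. However, whenever $\alpha<\alpha_0$ and $\beta>0$ the dispersion relation
\[
k(\rho\coth k+\coth hk)=\alpha+\beta k^2
\]
has a positive root, so a localized wave is expected to shed capillary ripples. We ask whether solitary waves can exist in spite of this.

\subsection{Previous work on surface waves}
For surface waves, gravity-capillary solitary waves were constructed at subcritical speeds in \cite{AK,IK1,BGT}. At supercritical speeds with weak surface tension, Beale \cite{Be}, Sun \cite{S1}, and Iooss and Kirchg\"assner \cite{IK2} found generalized solitary waves, which tend to periodic ripples. The ripples can be exponentially small \cite{Lo}. Whether they can be absent is a classical question, and the evidence points to a negative answer. Sun \cite{S2} proved nonexistence for small waves when the Bond number is close to $1/3$, and the computations in \cite{CVL} support the same conclusion over a wider range.

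\subsection{Previous work on internal waves}\label{prev}
Small internal solitary waves with strong interfacial tension are due to Kirrmann \cite{K} and to Sun and Shen \cite{SS}. The latter authors also obtained generalized solitary waves for weak tension. Nilsson \cite{N} determined the bifurcation diagram in the $(\beta,\alpha)$-plane, which looks the same as for surface waves, and constructed small solitary waves near three of its curves. Their stability is studied in \cite{CW}. All the decaying waves in these papers are subcritical. We know of no earlier existence theorem for solitary waves of \eqref{e1}--\eqref{e3} with $\beta>0$ and $\alpha<\alpha_0$.

When $\beta=0$ there are supercritical solitary waves \cite{AT1}. There are also \emph{bores}, which are strictly monotone solutions with $\eta(-\infty)=0$; see \cite{AT2,M} for small amplitudes. Bores have no counterpart among irrotational surface waves. They satisfy $\alpha=\alpha_*$ and $\eta(+\infty)=s_*$, where
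\[
\alpha_*=\frac{(1+\sqrt\rho)^2}{1+h},\qquad s_*=\frac{1-\sqrt\rho\,h}{1+\sqrt\rho}.
\]
The amplitude $s_*$ vanishes at the critical depth ratio $h_*=\rho^{-1/2}$, and $\alpha_0-\alpha_*=\alpha_*s_*^2/h$.

We use the following result of Chen, Walsh and Wheeler \cite{CWW1}, also stated as \cite[Theorem 1.1]{CWW2}. \emph{There are two curves of bores, one with $s_*>0$ and one with $s_*<0$. They are continuous in $C_b^{2+1/2}$, they emanate from $\eta=0$, $h=h_*$, and they come arbitrarily close to horizontal stagnation.} Moreover, the slope is unbounded along the first curve \cite{CWW3}. We shall see in Lemma \ref{bore} that the curves can be parametrized by $h$. We write them as $\{\eta^h:h\in I_\pm\}$, where $I_\pm$ are intervals with endpoint $h_*$.

\subsection{Results and outline of this paper}
Our first result concerns waves of large amplitude.

\begin{theorem}\label{large}
Let $J$ be a compact subinterval of $I_+$ or $I_-$. There are constants $B_J,C>0$ and a finite set $J_0\subset J$ with the following property. For each $h\in J\setminus J_0$, and each $B\in(0,B_J)$ outside a set (depending on $h$) which can accumulate only at $0$, the problem \eqref{e1}--\eqref{e3} has infinitely many solitary waves $(\eta_n,\alpha_n)$ with Bond number $B$. They are smooth, even, supercritical and exponentially decaying. The sequence $\alpha_n$ converges, and there are $L_n\to\infty$ such that
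\[
|\alpha_n-\alpha_*|+\norm{\eta_n-\eta^h(L_n-|\cdot|)}_{W^{1,\infty}(\R)}\le CB .
\]
\end{theorem}

These are table-top waves, raised above the rest level if $h<h_*$ and lowered if $h>h_*$. By \cite{CWW3}, their maximal slope can be made as large as we please. The second result shows that $B$ need not be small. Let $B_c$ be the value of $\beta_0/\alpha_0$ at $h=h_*$; it plays the role of the number $1/3$ for surface waves.

\begin{theorem}\label{small}
Let $\mathcal B$ be a compact subinterval of $(0,B_c)$. For every $h\ne h_*$ sufficiently close to $h_*$, and all but finitely many $B\in\mathcal B$, the problem \eqref{e1}--\eqref{e3} has infinitely many smooth, even, supercritical and exponentially decaying solitary waves with Bond number $B$. Uniformly in $x$,
\[
\eta_n(x)=\frac{s_*}{1+\exp\big(\lambda_0\kappa(|x|-L_n)\big)}+O(s_*^2),
\]
where $L_n\to\infty$, $\lambda_0=(\rho+\rho^{3/2})^{1/2}$ and $\kappa=|s_*|(\beta_0-\alpha_*B)^{-1/2}$.
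\end{theorem}

At each excluded parameter value there is a front with positive tension and no ripples at all. We do not know whether such values occur.

In section \ref{form} we write the problem as an equation for $\eta$. In section \ref{glue} we show that a sufficiently accurate approximate front gives a true front with ripples on its plateau side only, using a decomposition in the spirit of \cite{Be}. If the ripples do not vanish, this front can be joined to its mirror image at infinitely many distances. The cancellation of the tails of table-top waves was observed for coupled KdV equations by Fochesato, Dias and Grimshaw \cite{FDG}; related finite-dimensional dynamics is studied in \cite{LT}.

The main difficulty is to prove that the ripples do not vanish, since they are invisible to all orders of perturbation theory. In section \ref{long} we derive estimates for small fronts which are uniform from $\beta=0$ almost up to $\beta=\beta_0$. If fronts without ripples were not isolated, these estimates would allow us to continue them until they satisfy a fourth-order ODE. The ODE is treated in appendix \ref{ode} and yields a contradiction. This proves Theorem \ref{small}. In section \ref{big} we handle the singular perturbation $B\to0$ at a large bore. Analytic continuation in $h$ then gives Theorem \ref{large}.

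\section{Formulation of the traveling wave problem}\label{form}
\subsection{An equation for the interface}
We write $\Ho^j=C_b^{j+1/2}(\R)$ and $D=-i\partial_x$. For a positive function $\omega$ and a function space $E$, the space $\omega E$ has norm $\norm{u/\omega}_E$. Let $\gamma_0=1/(1+h)$ and $\omega_\gamma=\sech\gamma x$. A \emph{weight} is a translate of $e^{\gamma x}$, $(1+e^{\gamma x})^{-1}$ or $\omega_\gamma^{\pm1}$, with $|\gamma|\le\gamma_0$. We fix a smooth function $\chi$ which equals $0$ for $x\le0$ and $1$ for $x\ge1$.

Given $\eta$, solve \eqref{e1}--\eqref{e2} for bounded $\psi_i$. Denote the sum of the first two terms in \eqref{e3} by $\N(\eta)$, and the whole left-hand side, with $\beta=\alpha B$, by $\E(\eta,\alpha)$. We omit $\alpha$ when $\alpha=\alpha_*$. A subscript $\ell$ means that $\partial_x$ is replaced by $\ell\partial_x$ throughout. Thus $\E_\ell(\eta,\alpha)=0$ if and only if $\eta(\ell\,\cdot)$ solves the problem. These operators commute with translations and reflections in $x$.

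\begin{lemma}\label{local}
Let $j\ge2$, and let $\mathcal K$ be a bounded subset of $\Ho^j$ whose elements keep a fixed distance from the walls. Then $\N_\ell(\eta)\in\Ho^{j-1}$ is bounded and holomorphic in $(\eta,\ell,h)$ on a uniform complex neighborhood of $\mathcal K\times\{1\}\times\{h\}$. On this neighborhood, and for all weights $\omega,\tilde\omega$, the maps
\[
d\N_\ell(\eta):\omega\Ho^j\to\omega\Ho^{j-1},\qquad
d^2\N_\ell(\eta):\omega\Ho^j\times\tilde\omega\Ho^j\to\omega\tilde\omega\Ho^{j-1}
\]
are uniformly bounded. The same holds for $\E_\ell$, with $j-2$ in place of $j-1$.
\end{lemma}
\begin{proof}
Let $y_0$ be the middle of the channel and let $3\gamma_0<t<\pi\gamma_0$. For each $x_0$, the function $\cosh(3\gamma_0(x-x_0))\cos(t(y-y_0))$ is a positive strict supersolution of the Laplacian. The maximum principle and local Schauder estimates therefore solve the Dirichlet problem in each layer, with uniform bounds, in H\"older spaces weighted by $\omega\tilde\omega$. Map the layers to fixed strips by a transformation which is linear in $y$. The new coefficients are analytic in $(\eta,\eta_x,\eta_{xx},\ell,h)$, so a Neumann series gives the holomorphic extension. Differentiating the equations once and twice gives the weighted bounds.
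\end{proof}

If $\beta>0$, equation \eqref{e3} and Lemma \ref{local} show that solutions in $\Ho^2$ belong to every $\Ho^j$.

Let $\eta$ belong to every $\Ho^j$. A variation $u$ of $\eta$ changes $\psi_i$ by a harmonic function with interface values $-v_iu$, where $v_i=\psi_{iy}|_{y=\eta}$. By the Hopf lemma, $\inf v_i>0$. Hence
\begin{equation}\label{lin}
d\E(\eta)u=\rho v_1G_1(v_1u)+v_2G_2(v_2u)+qu+\beta(bu_x)_x,\qquad b=(1+\eta_x^2)^{-3/2}.
\end{equation}
Here $q$ is smooth and real, and $G_i$ is the Dirichlet--Neumann operator of layer $i$ with zero data on the wall. In particular $d\E(\eta)$ is symmetric. The complex potential maps layer $i$ conformally to a strip of width $d_i$, where $d_1=1$ and $d_2=h$. If $\xi_i(x)$ is its real part on the interface, then
\begin{equation}\label{kernel}
G_if(x)=\partial_x\,\mathrm{p.v.}\!\int\frac{\xi_i'(x')}{2d_i}
\coth\frac{\pi(\xi_i(x)-\xi_i(x'))}{2d_i}\,f(x')\,dx'.
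\end{equation}
Thus the kernel of $G_i$ is negative off the diagonal, and $G_i-D\coth D$ has a smooth kernel. By the barrier above, the latter kernel and its derivatives are $O(e^{-3\gamma_0|x-x'|})$. It follows that $d\N(\eta)$, conjugated by any weight, is an elliptic pseudodifferential operator of order one.

Since $\psi_{iy}>0$, we can write the streamline $\psi=p$ as $y=Y(x,p)$, for $-h\le p\le1$. Put
\[
\av f=\int_{-h}^0f\,dp+\rho\int_0^1f\,dp .
\]
The problem then has the Lagrangian
\begin{equation}\label{lag}
\av{\frac{Y_x^2+(Y_p-1)^2}{2Y_p}}-\frac\alpha2\eta^2-\beta\big(\sqrt{1+\eta_x^2}-1\big),\qquad \eta=Y(\cdot,0).
\end{equation}
Variations inside the layers give \eqref{e1}, and the interface term of the first variation is $\E(\eta,\alpha)$. For any profile $\eta$, translation invariance gives
\begin{equation}\label{flow}
\E(\eta,\alpha)\eta_x=\partial_x\bigg[\av{\frac{(Y_p-1)^2-Y_x^2}{2Y_p}}-\frac\alpha2\eta^2
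+\beta-\frac{\beta}{\sqrt{1+\eta_x^2}}\bigg].
\end{equation}
So if $\eta$ tends exponentially to $0$ at $-\infty$ and to $s$ at $+\infty$, then
\begin{equation}\label{force}
\int\E_\ell(\eta,\alpha)\eta_x\,dx=V(s,\alpha):=\frac{s^2}2\Big(\frac\rho{1-s}+\frac1{h+s}-\alpha\Big).
\end{equation}
For constants we have $\E(s,\alpha)=V_s(s,\alpha)$. Note also that
\[
V(s):=V(s,\alpha_*)=\frac{\alpha_*s^2(s-s_*)^2}{2(1-s)(h+s)}.
\]

\subsection{Spectrum of the flat states}
Assume that $s_*\neq0$ and let $s\in\{0,s_*\}$. Then $d\E(s)=m_s(D)$, where
\[
m_s(\xi)=\frac{\rho\,\xi\coth((1-s)\xi)}{(1-s)^2}+\frac{h^2\xi\coth((h+s)\xi)}{(h+s)^2}-\alpha_*-\beta\xi^2,
\qquad m_s(0)=V''(s)\ge\frac{s_*^2}{C}.
\]

\begin{lemma}\label{disp}
For $\beta>0$ the function $m_s$ has exactly one positive zero $k_s$. If $0<t\le\gamma_0$ and $m_s(it)>0$, then
\begin{equation}\label{symb}
|m_s(\xi)|\ge\frac{m_s(it)}{k_s^2+t^2}\,|\xi^2-k_s^2|\qquad\text{for }|\im\xi|\le t.
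\end{equation}
In this case $m_s(D):e^{\gamma x}\Ho^{j+2}\to e^{\gamma x}\Ho^j$ is invertible for $j\ge1$ and $0<|\gamma|\le t/2$. The norm of the inverse, and $k_s^{\pm1}$, are bounded by a polynomial in the reciprocals of $\beta$, $|\gamma|$, $|s_*|$ and $m_s(it)$. If a real right-hand side belongs to two of these spaces, the two solutions agree when the exponents have the same sign. Otherwise they differ by $\re(Ae^{ik_sx})$ for some $A\in\mathbb C$.
\end{lemma}
\begin{proof}
The partial fraction expansion of $\coth$ gives
\[
m_s(\xi)=m_s(0)+\sum_n\frac{c_n\xi^2}{\xi^2+p_n}-\beta\xi^2,\qquad c_n>0,\quad p_n>(\pi\gamma_0)^2.
\]
Thus $m_s(\xi)/\xi^2$ decreases from $+\infty$ to $-\beta$ on $(0,\infty)$. Its zero satisfies $m_s(0)/\beta\le k_s^2\le C(1+\beta^{-2})$. Eliminating $\beta$, we get
\[
m_s(\xi)=(k_s^2-\xi^2)\Big[\frac{m_s(0)}{k_s^2}+\sum_n\frac{c_n}{k_s^2+p_n}\Big(1-\frac{p_n}{\xi^2+p_n}\Big)\Big].
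\]
In the strip we have $|\xi^2+p_n|\ge p_n-t^2$. The real part of the bracket is therefore smallest at $\xi=it$, which proves \eqref{symb}.

The inverse is convolution with $(2\pi)^{-1}\int_{\im\xi=-\gamma}e^{i\xi x}m_s(\xi)^{-1}d\xi$. Moving the contour by $\pm\gamma/2$ shows that this kernel is $O(e^{\gamma x-|\gamma x|/2})$, with a polynomial constant. The equation itself then supplies two further derivatives. The last statement follows from the residue theorem.
\end{proof}

By an \emph{exact front} we mean a solution with $\beta>0$ and $\alpha=\alpha_*$ such that $\eta-s_*\chi\in\omega_\gamma\Ho^3$ for some $\gamma>0$.

\begin{lemma}\label{decay}
Let $\eta$ be an exact front, let $0<t\le\gamma_0$, and suppose that $m_0(it)$ and $m_{s_*}(it)$ are positive. Then $\eta-s_*\chi$, and every exponentially decaying element of $\ker d\E(\eta)$, belong to $\omega_{t/2}\Ho^j$ for all $j$. For $0<\gamma\le t/2$ the operator $d\E(\eta):\omega_\gamma\Ho^3\to\omega_\gamma\Ho^1$ is Fredholm.
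\end{lemma}
\begin{proof}
At the end where $\eta\to s$, Lemma \ref{local} shows that $m_s(D)(\eta-s)$ decays twice as fast as $\eta-s$. By Lemma \ref{disp} we can therefore double the rate repeatedly, until it reaches $t/2$. For $u$ in the kernel we argue in the same way with $m_s(D)u=(d\E(s)-d\E(\eta))u$. A parametrix is obtained by patching the two inverses from Lemma \ref{disp} with a local elliptic parametrix.
\end{proof}

\section{From approximate fronts to solitary waves}\label{glue}
Consider a family of pairs $(h,B)$, with $h$ in a compact subset of $(0,\infty)$ and $B>0$ bounded, to each of which a small number $\delta>0$ is attached. Suppose that for each integer $N$ and each pair we are given a number $\gamma\in(0,\gamma_0/4]$, a function $\zeta\in C_c^\infty(-\infty,0)$ and a profile $\eta_a$.

We call a quantity \emph{moderate} if it is at most $C_N\delta^{-M}$, and \emph{negligible} if it is at most $C_N\delta^{N-M}$, where $M$ does not depend on $N$. We always take $N$ large first and then $\delta$ small. A map is moderate if it is holomorphic, with a moderate bound, on a complex ball whose radius has a moderate reciprocal. Derivatives and compositions of moderate maps are moderate, by Cauchy's estimates. So are implicit functions, by the contraction principle, provided the linearization has a moderate inverse.

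\begin{theorem}\label{alt}
Let $\A=d\E(\eta_a)$, and assume the following.
\begin{itemize}
\item[H1] The profiles $\eta_a$ are bounded in each $\Ho^j$ and keep a fixed distance from the walls. In $\omega_{4\gamma}\Ho^4$, the function $\eta_a-s_*\chi$ is moderate and $\E(\eta_a)$ is negligible.
\item[H2] The numbers $m_0(4i\gamma)$, $m_{s_*}(4i\gamma)$, $\gamma$, $B$ and $|s_*|$ are positive and have moderate reciprocals.
\item[H3] The function $\zeta$ is moderate in $\omega_\gamma\Ho^1$. For $t=\pm\gamma/2$ and $u\in e^{tx}H^3$,
\[
\norm u_{e^{tx}L^2}\le C_N\delta^{-M}\Big(\norm{\A u}_{e^{tx}H^1}+\Big|\int\zeta u\,dx\Big|\Big).
\]
\end{itemize}
Then at least one of the following statements holds.
\begin{enumerate}
\item There is an exact front $\eta_a+w$, with $w$ negligible in $\mathcal W=\{w\in\omega_\gamma\Ho^3:\int\zeta w\,dx=0\}$.
\item There is a sequence of even, exponentially decaying, supercritical solitary waves $(\eta_n,\alpha_n)$ with Bond number $B$. The numbers $\alpha_n$ converge, and for some $L_n\to\infty$ both $\alpha_n-\alpha_*$ and $\norm{\eta_n-\eta_a(L_n-|\cdot|)}_{W^{1,\infty}}$ are negligible.
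\end{enumerate}
\end{theorem}

The rest of this section contains the proof. We write $k=k_{s_*}$ and regard $A\in\mathbb C$ as a pair of real variables.

\subsection{Periodic waves}
We solve $\E_\ell(P,\alpha)=0$ near $(P,\ell,\alpha)=(s_*,1,\alpha_*)$, among $2\pi/k$-periodic functions in $\Ho^3$. Let $\re(Ae^{ikx})$ be the first harmonic of $P$. By \eqref{symb} the sum of $|m_{s_*}(nk)|^{-1}$ over $n\ne\pm1$ is moderate. Hence $m_{s_*}(D)$ has a moderate inverse on the other harmonics, and we can make a Lyapunov--Schmidt reduction.

Invariance under translations and reflections puts the reduced equation in the form $A\,\Gamma(|A|^2,\alpha,\ell)=0$. Here $\Gamma$ is real and $\Gamma(0,\alpha_*,\ell)=m_{s_*}(\ell k)$. By \eqref{symb}, the number $km_{s_*}'(k)$ has a moderate reciprocal. We can therefore solve $\Gamma=0$ for $\ell$, and we obtain moderate maps $P(A,\alpha)$ and $\ell(A,\alpha)$. They satisfy
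\[
P(A,\alpha_*)=s_*+\re(Ae^{ikx})+O(|A|^2),\qquad \ell(A,\alpha_*)=1+O(|A|^2).
\]
The wave $P$ is an even function of $kx+\arg A$. For $A=0$ it is a constant $s(\alpha)$ with $V_s(s(\alpha),\alpha)=0$, so that
\begin{equation}\label{dV}
\frac{d}{d\alpha}V(s(\alpha),\alpha)=-\frac12s(\alpha)^2 .
\end{equation}

\subsection{Fronts with ripples on one side}
For $z=(w,A,\alpha)\in\mathcal W\times\mathbb C\times\R$ near $z_0=(0,0,\alpha_*)$, let
\[
\eta(z)=\eta_a+\chi\,(P(A,\alpha)-s_*)+w,\qquad \F(z)=\E_{\ell(A,\alpha)}(\eta(z),\alpha).
\]
We compare $\eta(z)$ with the solution $0$ on the left and with the solution $P$ on the right. Lemma \ref{local} then shows that $\F$ is a moderate map into $\omega_\gamma\Ho^1$. Its derivative is
\[
d\F(z_0)(w,A,a)=\A\big(w+\chi\re(Ae^{ikx})\big)+a\F_\alpha,\qquad \F_\alpha:=\partial_\alpha\F(z_0).
\]

\begin{lemma}
The operator $d\F(z_0)$ has a moderate inverse.
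\end{lemma}
\begin{proof}
Let $\varphi=\eta_a'$. Then $\A\varphi=\E(\eta_a)_x$ is negligible. Apply \eqref{force} to $\eta(0,0,\alpha)$ and differentiate in $\alpha$. By \eqref{dV},
\begin{equation}\label{trans}
\int\F_\alpha\varphi\,dx+\frac12s_*^2\quad\text{is negligible.}
\end{equation}
Since $\A$ is elliptic and $1/\beta$ is moderate, H3 also holds with $H^3$ in place of $L^2$.

We first invert the map $(u,a)\mapsto\A u+a\F_\alpha\in e^{\gamma x/2}H^1$, where $u\in e^{\gamma x/2}H^3$ and $\int\zeta u=0$. Suppose that $\A u+a\F_\alpha=f$. Pairing with $\varphi$ bounds $|a|$ by a moderate multiple of $\norm f$ plus a negligible multiple of $\norm u$. Together with H3, this bounds $(u,a)$ by a moderate multiple of $\norm f$. So the map is injective and has closed range.

If it were not onto, some $v\neq0$ would satisfy $\A v=c\zeta$, with $c\in\R$, and $\int\F_\alpha v=0$. By ellipticity $v\in e^{-\gamma x/2}H^3$, and we give it norm one. Since $\int\varphi=s_*$, applying H3 to $\varphi$ with both signs shows that $1/\int\zeta\varphi$ is moderate. The identity $c\int\zeta\varphi=\int v\A\varphi$ then makes $c$ negligible. By H3, $v-c'\varphi$ is negligible, where $c'=\int\zeta v/\int\zeta\varphi$. Now \eqref{trans} shows that $c'$ is negligible. Hence so is $v$, which is a contradiction.

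Finally let $f\in\omega_\gamma\Ho^1$, and let $(u,a)$ be the solution just found. By Sobolev embedding and the equation, $u\in e^{\gamma x/2}\Ho^3$. Write
\[
m_s(D)u=f-a\F_\alpha-(\A-d\E(s))u .
\]
By H1 and Lemma \ref{local}, the right-hand side lies in $e^{\gamma x/2}\Ho^1$. It also lies in $e^{\gamma x}\Ho^1$ if $s=0$, and in $e^{-\gamma x}\Ho^1$ if $s=s_*$. Lemma \ref{disp} gives $u\in e^{\gamma x}\Ho^3$ and $u-\re(Ae^{ikx})\in e^{-\gamma x}\Ho^3$ for a unique $A$. Thus $w=u-\chi\re(Ae^{ikx})\in\mathcal W$, and all bounds are moderate.
\end{proof}

Consequently there is an $M_0$, independent of $N$, such that the map
\begin{equation}\label{newton}
z\mapsto z-d\F(z_0)^{-1}\F(z)
\end{equation}
has Lipschitz constant at most $1/4$ on the ball $\norm{z-z_0}\le2\delta^{M_0}$. As $\F(z_0)$ is negligible, $\F$ has a unique zero $z_\infty=(w_\infty,A_\infty,\alpha_\infty)$ in this ball, and $z_\infty-z_0$ is negligible.

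If $A_\infty=0$, then \eqref{force} gives $V(s(\alpha_\infty),\alpha_\infty)=0$. By \eqref{dV} we get $\alpha_\infty=\alpha_*$, and so $\ell=1$. This is the first alternative of Theorem \ref{alt}.

\subsection{Joining two fronts}
Suppose that $A_\infty\ne0$, and keep $(h,B)$ and $N$ fixed. Write $f^L(x)=f(2L-x)$. With $u=\eta(z)-P$, and suppressing the arguments $\ell(A,\alpha)$ and $\alpha$, define
\begin{align*}
\mathcal I_L(z)&=\E(P+u+u^L)-\E(P+u)-\E(P+u^L)+\E(P)\\
&=\int_0^1\!\!\int_0^1d^2\E(P+t_1u+t_2u^L)[u,u^L]\,dt_1\,dt_2 .
\end{align*}
For large $L$ the profiles in this integral keep away from the walls. Since $u\in(1+e^{\gamma x})^{-1}\Ho^3$, Lemma \ref{local} bounds $\mathcal I_L$ in $(1+e^{\gamma x})^{-1}(1+e^{\gamma(2L-x)})^{-1}\Ho^1$, uniformly in $L$. Choose a smooth $\theta$ with $\theta(x)+\theta(-x)=1$ and $\theta=0$ for $x\ge1$, and let $\theta_L=\theta(\cdot-L)$. Then
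\[
\norm{\theta_L\mathcal I_L(z)}_{\omega_\gamma\Ho^1}\le Ce^{-\gamma L}.
\]
This holds for complex $z$ near $z_\infty$, so the derivative in $z$ obeys the same bound. For large $L$, the equation
\begin{equation}\label{split}
\F(z)+\theta_L\mathcal I_L(z)=0
\end{equation}
therefore has a unique solution $z(L)$ in a fixed small closed ball about $z_\infty$, and $z(L)\to z_\infty$ as $L\to\infty$.

The component $A(L)$ is continuous. Indeed, if $L_n\to L$, then a subsequence of $z(L_n)$ converges, the first component locally in $C^3$. The limit lies in the same ball and solves \eqref{split}, by Lemma \ref{local} with the weight $\omega_\gamma^{-1}$. Hence it equals $z(L)$.

Since $A(L)\to A_\infty\ne0$, there are arbitrarily large $L$ with
\[
kL+\arg A(L)\in\pi\mathbb Z .
\]
For these $L$ we have $P^L=P$, and hence $\mathcal I_L^L=\mathcal I_L$. Equation \eqref{split} and its reflection read
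\[
\E(P+u)=-\theta_L\mathcal I_L,\qquad \E(P+u^L)=-(1-\theta_L)\mathcal I_L .
\]
Since $\E(P)=0$, the definition of $\mathcal I_L$ gives $\E(P+u+u^L)=0$.

The solution $P+u+u^L=\eta(z(L))+u^L$ is even about $L$, and it is $O(e^{\gamma x})$ as $x\to-\infty$. On $x\le L$ it differs from $\eta_a$ by a negligible function plus $O(e^{-\gamma L})$. We translate it and undo the dilation, noting that $\ell-1$ is negligible. The resulting waves are supercritical because $1/(\alpha_0-\alpha_*)$ is moderate. This gives the second alternative and proves Theorem \ref{alt}.\qed

\section{Nearly critical depth ratio}\label{long}
\subsection{Change of variables}
Let $h\neq h_*$ be near $h_*$, and let $0\le\beta<\beta_0$ and $\alpha=\alpha_*$. Put
\[
\epsilon=s_*,\qquad \tau=\beta_0-\beta,\qquad \mu=\frac\epsilon\tau,\qquad \kappa=\frac{|\epsilon|}{\sqrt\tau},\qquad X=\kappa x .
\]
We assume only that $|\mu|$ is small. Note that $|\epsilon|\le C\kappa$ and $\kappa\le C|\mu|$. Constants in sections \ref{apriori} and \ref{isolated} do not depend on $\beta$. Taylor expansion gives
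\begin{equation}\label{gap}
m_s(i\kappa t)=\epsilon^2\big(\lambda_0^2-t^2+O(\mu)\big)\qquad\text{for }s\in\{0,s_*\},\ 0\le t\le\lambda_0 .
\end{equation}

Let $\phi(p)=1-p$ for $p\ge0$ and $\phi(p)=1+p/h$ for $p\le0$, so that $\av{\phi^2}=\beta_0$. Write
\[
Y=p+\epsilon U,\qquad U=u(X)\phi(p)+\epsilon Z(X,p),\qquad Z=0\ \text{ for }p=-h,0,1,
\]
and set $\bv=(u,U_X,Z_p)$. Variations of $U$ are written in the same way as $\Phi=f\phi+\epsilon G$, with $\bw=(f,\Phi_X,G_p)$. Define
\[
\mathfrak b(\Phi,\tilde\Phi)=\frac{\langle\Phi\tilde\Phi\rangle-\beta f\tilde f}{\tau}
=f\tilde f+\mu\big(f\langle\phi\tilde G\rangle+\tilde f\av{\phi G}\big)+\kappa^2\langle G\tilde G\rangle .
\]
Since $Z_p$ has mean zero in each layer, the Lagrangian \eqref{lag} divided by $\epsilon^4$ is
\begin{equation}\label{slag}
\frac12\mathfrak b(U_X,U_X)+\frac12\av{Z_p^2}+W(u)+\mu\av{R(\bv)}+\mu\beta S(u_X).
\end{equation}
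Here $W(u)=\epsilon^{-4}V(\epsilon u)$ and, with $Y_p=1+\epsilon u\phi_p+\epsilon^2Z_p$,
\begin{align*}
R&=-\frac{(u\phi_p+\epsilon Z_p)U_X^2}{2Y_p}+\frac{\tau Z_p^2}{2\epsilon}\Big(\frac1{(1+\epsilon u\phi_p)^2Y_p}-1\Big),\\
S(t)&=\frac{1+\frac12\epsilon^2\kappa^2t^2-\sqrt{1+\epsilon^2\kappa^2t^2}}{\mu\epsilon^4}.
\end{align*}
On any bounded set, $W$, $R$, $S$ and their derivatives are uniformly bounded for small $\mu$. Moreover $\mu S=O(\kappa^4)$ and $W=W_0+O(\epsilon)$, where
\[
W_0(u)=\tfrac12\lambda_0^2u^2(1-u)^2 .
\]
The equation $u''=W_0'(u)$ has the heteroclinic solution $u_0=(1+e^{-\lambda_0X})^{-1}$.

We call $\eta\in\bigcap_j\Ho^j$ a \emph{$K$-profile} if
\begin{equation}\label{Kprof}
\sup|u-u_0|\le r_0,\qquad \sup\,(|\bv|+|\bv_X|)\le K .
\end{equation}
The small number $r_0$ is fixed in the next proof and does not depend on $K$. We always take $K$ so large that $\bv=(u_0,u_0'\phi,0)$ satisfies the second inequality strictly.

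\subsection{A priori estimates}\label{apriori}
Let $\vartheta=\pm\lambda_0/16$ and $\varpi=e^{2\vartheta X}$. In this subsection $\norm f^2$ means $\int\varpi f^2dX$, or $\int\varpi\av{f^2}dX$ if $f$ depends on $p$. We also write $\norm f_1=\norm f+\norm{f_X}$ and
\[
\tn\Phi=\norm\bw+\sqrt\beta\,\norm{f_X}.
\]
Fix $0\le\zeta_0\in C_c^\infty(-1,0)$ with $\int\zeta_0=1$. The linearized Euler--Lagrange equation of \eqref{slag}, with sources $c_0$, $\mathbf c$ and $c_1$, states that for all test variations $\tilde\Phi$
\begin{multline}\label{weak}
\int\Big[\mathfrak b(\Phi_X,\tilde\Phi_X)+\langle G_p\tilde G_p\rangle+(W''(u)f+c_0)\tilde f\\
+\mu\av{(R''(\bv)\bw+\mathbf c)\cdot\tilde\bw}+\mu\beta(S''(u_X)f_X+c_1)\tilde f_X\Big]dX=0 .
\end{multline}

\begin{lemma}\label{rellich}
For each $K$ there are $\mu_0,C>0$ such that the following holds when $|\mu|\le\mu_0$ and $\eta$ is a $K$-profile. If $\Phi$ solves \eqref{weak}, is smooth in each layer, and has finite norm together with its derivatives, then
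\[
\tn\Phi\le C\Big(\Big|\int\zeta_0f\,dX\Big|+\mathcal S\Big),\qquad
\mathcal S=\norm{c_0}_1+|\mu|^{1/2}\big(\norm{\mathbf c}_1+\sqrt\beta\,\norm{c_1}_1\big).
\]
\end{lemma}
\begin{proof}
\emph{Step 1.} The form $\mathfrak b$ is indefinite, and we remove its leading part by a Rellich multiplier. Take $\tilde\Phi=\varpi(\Phi-\vartheta^{-1}\Phi_X)$. After integration by parts, the first two terms of \eqref{weak} become
\[
2\norm{G_p}^2-2\vartheta^2\int\varpi\,\mathfrak b(\Phi,\Phi)\,dX,
\]
and $|\mathfrak b(\Phi,\Phi)|\le2f^2+C|\mu|\av{G_p^2}$. In the other terms we integrate by parts once to remove the extra derivative. For instance,
\[
\int\varpi R''\bw\cdot\bw_X\,dX=-\frac12\int(\varpi R'')_X\,\bw\cdot\bw\,dX,
\]
which is controlled by \eqref{Kprof}. The terms with $W''$ and $S''$ are handled in the same way, using $u_{XX}=U_{XX}(\cdot,0)$. In the source terms the derivative is moved onto the source. We obtain
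\begin{equation}\label{st1}
\norm{G_p}\le C\big(\norm f+|\mu|^{1/2}\tn\Phi+\mathcal S\big).
\end{equation}

\emph{Step 2.} Take the Fourier transform in $X$ at a frequency $\lambda$ with $\im\lambda=\vartheta$. In this step $\Phi,f,G$ denote the transforms, and $|\cdot|$ denotes $\av{|\cdot|^2}^{1/2}$ for functions of $p$. Let $E$ be the sum of $|f|$, $|G_p|$ and the moduli of the transforms of the three functions
\[
W''f+c_0,\qquad \mu(R''\bw+\mathbf c),\qquad \mu\sqrt\beta\,(S''f_X+c_1).
\]
For every $\tilde\Phi=\tilde f\phi+\epsilon\tilde G$ depending on $p$ only, \eqref{weak} gives
\begin{equation}\label{ft}
|\lambda^2\mathfrak b(\Phi,\tilde\Phi)|\le CE\big(|\lambda\tilde\Phi|+|\tilde G_p|+|\tilde f|+\sqrt\beta\,|\lambda\tilde f|\big).
\end{equation}
We claim that
\begin{equation}\label{st2}
|\lambda\Phi|+\sqrt\beta\,|\lambda f|\le CE .
\end{equation}
Let $\Lambda=\kappa|\lambda|$, and let $\Lambda_0$ be a large constant. If $\Lambda\le\Lambda_0$, take $\tilde\Phi=\bar f\phi-\epsilon\bar G$. Then $\re\mathfrak b(\Phi,\tilde\Phi)=|f|^2-\kappa^2|G|^2$, and $|\epsilon\lambda|\le C\Lambda_0$. So \eqref{ft} yields $|\lambda f|^2\le CE(E+|\lambda f|)$, and \eqref{st2} follows.

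If $\Lambda>\Lambda_0$, let $\theta(p)=\min(1,\Lambda|p|)$, and take $\tilde f=0$ and $\tilde G=\theta\bar\Phi$. From $\Phi=f\phi+\epsilon G$ we have $|\Phi_p|\le C(|\Phi|+|\epsilon|E)$. Hence \eqref{ft} gives
\[
|\mu||\lambda|^2\av{\theta\Phi\bar\Phi}\le CE\big(\kappa|\lambda\Phi|+|\epsilon|E\big).
\]
Poincar\'e's inequality on $|p|\le2/\Lambda$ gives $|\Phi|^2\le C\av{\theta\Phi\bar\Phi}+C\Lambda^{-2}|\Phi_p|^2$. For large $\Lambda_0$ it follows that
\[
|\lambda\Phi|^2\le C\Big(\frac{\kappa}{|\mu|}E|\lambda\Phi|+\frac{\epsilon}{\mu}E^2+\frac{\epsilon^2}{\kappa^2}E^2\Big)
=C\big(\sqrt\tau E|\lambda\Phi|+2\tau E^2\big).
\]
Thus $|\lambda\Phi|\le CE$. The choice $\tilde\Phi=\bar\Phi$ now gives $\beta|\lambda f|^2\le|\lambda\Phi|^2+C\tau E(E+\sqrt\beta|\lambda f|)$, which completes the proof of \eqref{st2}.

We return to the untransformed functions. Plancherel's theorem, \eqref{st1} and \eqref{st2} show that, for small $\mu$,
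\begin{equation}\label{st3}
\tn\Phi\le C(\norm f+\mathcal S).
\end{equation}

\emph{Step 3.} Since $|\vartheta|<\lambda_0$, the operator $\mathcal H=-\partial_X^2+W_0''(u_0)$ is Fredholm from $e^{-\vartheta X}L^2$ to $e^{-\vartheta X}H^{-2}$. Its kernel is spanned by $u_0'$, so
\[
\norm f\le C_0\Big(\norm{\mathcal Hf}_{e^{-\vartheta X}H^{-2}}+\Big|\int\zeta_0f\,dX\Big|\Big).
\]
Taking $\tilde G=0$ in \eqref{weak} bounds this norm of $\mathcal Hf$ by $C_0r_0\norm f+C|\mu|\tn\Phi+C\mathcal S$. Here $C_0$ does not depend on $K$. We fix $r_0$ with $C_0^2r_0\le1/2$, and conclude from \eqref{st3}.
\end{proof}

\begin{lemma}\label{compact}
Let $\eta$ be an exact front which is a $K$-profile, with $u(0)=1/2$. If $|\mu|$ is small, depending only on $K$, then for both signs of $\vartheta$
\[
\norm{e^{\vartheta X}u_X}_{H^3}\le C,\qquad \sup_p\big(\norm{Z(\cdot,p)}_{H^3}+\norm{Z_p(\cdot,p)}_{H^3}\big)\le C|\mu| .
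\]
Moreover $u_X(0)>0$, and both inequalities in \eqref{Kprof} are strict.
\end{lemma}
\begin{proof}
By \eqref{gap} and Lemma \ref{decay}, the derivatives of $u$ are $O(e^{-\lambda_0|X|/4})$. The proof of Lemma \ref{local} gives the same decay for $U_X$ and its derivatives. So Lemma \ref{rellich} applies to $\Phi=\partial_X^jU$, for $j\geq1$. Let $N_j=\tn{\partial_X^jU}$. The integrals $\int\zeta_0\partial_X^ju$ are bounded, since $u$ is. For $j=1$ there are no sources, and therefore $N_1\le C$.

For $j\ge2$ the source is $\mathbf c=\partial_X^jR'(\bv)-R''(\bv)\partial_X^j\bv$, and $c_0$ and $c_1$ are formed in the same way from $W'(u)$ and $S'(u_X)$. Each term of $\mathbf c$ and $\mathbf c_X$ is a bounded function times a product of derivatives of $\bv_X$ of total order at most $j-1$. We use the bound on $\bv_X$ in \eqref{Kprof} and the Gagliardo--Nirenberg inequalities on unit intervals in $X$. Treating $c_0$ and $c_1$ likewise, we get
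\[
\norm{\mathbf c}_1+\sqrt\beta\,\norm{c_1}_1\le C\sum_{i=1}^jN_i,\qquad
\norm{c_0}_1\le C\sum_{i=1}^j\norm{\partial_X^iu}.
\]
The identity $\phi\,\partial_X^ju=\partial_X^jU-\epsilon\partial_X^jZ$ gives $\norm{\partial_X^ju}\le C(N_{j-1}+|\epsilon|N_j)$. Hence
\[
N_j\le C\Big(1+\sum_{i<j}N_i+|\mu|^{1/2}N_j\Big),
\]
and so $N_j\le C$ for $j\le4$.

Inside each layer the Euler--Lagrange equation is
\begin{equation}\label{Zeq}
(Z_p+\mu R_{Z_p})_p+\mu(U_X+\epsilon R_{U_X})_X=0 .
\end{equation}
Since $U_{Xp}=u_X\phi_p+\epsilon Z_{pX}$, it can be written as $Z_{pp}=\mu\,\mathbf a(\bv)\cdot\bv_X$, with $\mathbf a$ uniformly smooth. Thus $Z_{pp}=O(\mu)$ in $L^2_pH^3_X$, and the boundary conditions give the bound on $Z$.

The remaining equation is
\begin{equation}\label{ueq}
-u_{XX}+W'(u)=\mu\av{\phi Z_{XX}-R_u+(\phi R_{U_X})_X}+\mu\beta S'(u_X)_X .
\end{equation}
Along any sequence with $\mu\to0$, a subsequence of $u$ converges in $C_b^2(\R)$. The limit solves $u''=W_0'(u)$, connects $0$ to $1$ and has $u(0)=1/2$, so it is $u_0$. Hence $\bv\to(u_0,u_0'\phi,0)$ uniformly, together with its $X$-derivative. This proves the last assertion.
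\end{proof}

\subsection{Exact fronts are isolated}\label{isolated}
Fix $K$, and let $\mu_0$ be small enough for Lemmas \ref{rellich} and \ref{compact}. Let $\Omega_\epsilon=(0,\beta_0-|\epsilon|/\mu_0)$. Denote by $T_\epsilon$ the set of $\beta\in\Omega_\epsilon$ for which some $K$-profile with $u(0)=1/2$ is an exact front.

\begin{theorem}\label{discrete}
For all sufficiently small $\epsilon\ne0$, the set $T_\epsilon$ has no accumulation point in $\Omega_\epsilon$.
\end{theorem}
\begin{proof}
We first show that if there is an accumulation point, then $T_\epsilon=\Omega_\epsilon$. Suppose that distinct $\beta_n\in T_\epsilon$ converge to $\beta\in\Omega_\epsilon$, and let $\eta_n$ be corresponding fronts. By Lemma \ref{compact} they approach their limits at a uniform exponential rate and are bounded in $\Ho^3$. By \eqref{e3} they are then bounded in every $\Ho^j$. So for small $\gamma>0$ a subsequence converges in $s_*\chi+\omega_\gamma\Ho^3$. The limit $\eta$ is an exact front and a $K$-profile, and Lemma \ref{compact} applies to it.

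By Lemmas \ref{decay} and \ref{rellich}, the Fredholm operator $d\E(\eta)$ has kernel $\R\eta_x$. Since $\eta_x(0)\ne0$, its restriction to $\{w(0)=0\}$ has a bounded left inverse $\mathcal T$. For $\beta'$ near $\beta$, the equation $\mathcal T\E(\eta+w)=0$, with $\beta'$ in place of $\beta$, has a unique small solution $w(\beta')$ in this subspace. It is analytic in $\beta'$. The analytic function $\beta'\mapsto\E(\eta+w(\beta'))$ vanishes at infinitely many $\beta_n$, and hence identically. Since \eqref{Kprof} is strict for $\eta$, a neighborhood of $\beta$ lies in $T_\epsilon$. The set of accumulation points is thus open and closed in $\Omega_\epsilon$, and $T_\epsilon=\Omega_\epsilon$.

If the theorem fails, then $T_\epsilon=\Omega_\epsilon$ along a sequence $\epsilon\to0$ of fixed sign. Take any $\mu$ of this sign with $0<|\mu|<\mu_0$, and consider the fronts with $\beta=\beta_0-\epsilon/\mu$. Then $\tau\to0$, $\kappa\to0$ and $R\to-\frac12u\phi_pU_X^2$. Lemma \ref{compact} allows us to pass to the limit in \eqref{Zeq} and \eqref{ueq} along a subsequence. The first equation becomes $Z_{pp}=-\mu\phi u_{XX}$, so
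\[
\av{\phi Z}=\mu c_4u_{XX},\qquad c_4=\frac{\rho+h_*^3}{45}.
\]
Since $\av{\phi^2\phi_p}=(1-\rho)/3$, the second becomes, in the variable $X/\sqrt{|\mu|}$,
\begin{equation}\label{fourth}
c_4u''''+(P-\nu u)u''-\frac\nu2u'^2=W_0'(u),\qquad P=\frac1{|\mu|},\quad \nu=\frac{1-\rho}3\,\operatorname{sgn}\mu .
\end{equation}
The limit $(u,u',u'',u''')$ tends exponentially to the equilibrium $u=0$ at $-\infty$ and to the equilibrium $u=1$ at $+\infty$. We have such a solution for every $P>1/\mu_0$, which contradicts Lemma \ref{odelemma} in the appendix.
\end{proof}

\subsection{Proof of Theorem \ref{small}}
For $B\in\mathcal B$ and small $\epsilon$, both $\beta=\alpha_*B$ and $\tau$ are bounded away from zero. We apply Theorem \ref{alt} with $\delta=|\epsilon|$, $\gamma=\lambda_0\kappa/8$ and $\zeta(x)=\kappa\zeta_0(\kappa x)$. Hypothesis H2 follows from \eqref{gap}.

To verify H1, regard $\tau$ as an independent parameter and rescale the lower layer to unit width. Then \eqref{slag} is smooth in $\epsilon$ at $\epsilon=0$. We solve \eqref{Zeq} and \eqref{ueq} by formal series
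\[
u=u_0+\sum_{j\ge1}\epsilon^ju_j,\qquad Z=\sum_{j\ge1}\epsilon^jZ_j .
\]
At order $j$ the equations are $\partial_p^2Z_j=g_j$ and $\mathcal Hu_j=f_j$, where $g_j$ and $f_j$ are determined by the earlier terms. The first variation of the action at the series truncated before order $j$, in the direction $(u_X,Z_X)$, equals $W(1)-W(0)=0$. The coefficient of $\epsilon^j$ in this identity gives $\int f_ju_0'=0$, so the equations are solvable. All the corrections and their derivatives are $O(e^{-3\lambda_0|X|/4})$.

Truncate at order $N$ and let $\eta_a=\epsilon u(\kappa x)$. The difference between the true height function of $\eta_a$ and the truncated one vanishes on the boundary of each layer. It solves a linear elliptic equation, close to Laplace's equation, with a negligible right-hand side. It is therefore negligible in the weighted H\"older norms. This gives H1, and it shows that $\eta_a$ is a $K$-profile for a fixed $K$.

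To verify H3, let $f\in C_c^\infty(\R)$, and let $\Phi$ be the variation of $U$ induced by the variation $f$ of $u$. Then \eqref{weak} holds with $c_0(\kappa x)=-\epsilon^{-2}\A[f(\kappa\,\cdot)](x)$ and no other sources. Lemma \ref{rellich} and density give H3.

In the first alternative of Theorem \ref{alt}, a small translate of $\eta_a+w$ is a $K$-profile with $u(0)=1/2$, so that $\alpha_*B\in T_\epsilon$. By Theorem \ref{discrete} this happens for only finitely many $B\in\mathcal B$. For all other $B$ the second alternative holds.\qed

\section{Large amplitude}\label{big}
\subsection{Properties of bores}
In this subsection $B=0$. We take $\zeta=\zeta_0$ and translate each bore so that $\int\zeta(\eta-s_*/2)\,dx=0$. The Lagrangian \eqref{lag} is strictly convex in $\nabla Y$. Difference quotients in $x$ and Schauder estimates for transmission problems therefore show that a bore belongs to every $\Ho^j$. The simplicity of the kernel at a monotone front is also used in \cite{CWW1}; we include a proof suited to our formulation.

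\begin{lemma}\label{bore}
Let $\eta$ be a bore and let $\mathcal Mu=d\E(\eta)u+\zeta\int\zeta u\,dx$. For weights $\omega$ with a sufficiently small exponent, $\mathcal M$ is invertible from $\omega H^{r+1}$ to $\omega H^r$ for $r\in\R$, and from $\omega\Ho^{j+1}$ to $\omega\Ho^j$ for $j\geq1$. The two curves of section \ref{prev} are graphs $h\mapsto\eta^h$. Near any compact subinterval of $I_\pm$, the function $\eta^h-s_*\chi\in\omega_{4\gamma}\Ho^j$ is analytic in $h$, for all $j$ and all small $\gamma>0$.
\end{lemma}
\begin{proof}
For $\beta=0$ the limiting symbols $m_0$ and $m_{s_*}$ are bounded below by a positive multiple of $1+|\xi|$. So the self-adjoint elliptic operator $\A_0=d\E(\eta):H^1\to L^2$ is Fredholm of index zero. The positive function $\varphi=|\eta_x|$ belongs to $L^1\cap L^\infty$ and satisfies $\A_0\varphi=0$. By \eqref{lin} and \eqref{kernel}, the kernel of $\A_0$ off the diagonal is $-\mathcal J(x,x')$ with $\mathcal J>0$. For $u\in C_c^\infty$ we therefore have
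\[
\int u\A_0u\,dx=\frac12\iint\mathcal J(x,x')\varphi(x)\varphi(x')\Big(\frac{u(x)}{\varphi(x)}-\frac{u(x')}{\varphi(x')}\Big)^2dx\,dx' .
\]
By Fatou's lemma the inequality $\ge$ holds for $u\in H^1$. Hence $\mathcal M$ is injective, and so it is invertible from $H^1$ to $L^2$. Conjugation by a weight with a small exponent is a small perturbation. By Beals' theorem \cite{Bs}, an operator with symbol in $S^1_{1,0}$ which is invertible from $H^1$ to $L^2$ has an inverse with symbol in $S^{-1}_{1,0}$. This gives invertibility in the other spaces. Since $\mathcal M\varphi$ is a multiple of $\zeta$, the function $\varphi$ and its derivatives decay exponentially.

Now apply the implicit function theorem to $\E(\eta)+\zeta\int\zeta(\eta-s_*/2)\,dx=0$, with $h$ as parameter. It gives an analytic branch in the weighted spaces, and local uniqueness in $\Ho^2$. By \eqref{force} the added term vanishes on the branch. Each curve of bores thus lies in a connected one-dimensional manifold on which $h$ is everywhere a local coordinate. Hence $h$ is a global coordinate on it.
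\end{proof}

\begin{lemma}\label{smallbore}
Write $\eta^h$ in the variables of section \ref{long}, with $\beta=0$, and translate it so that $u(0)=1/2$. As $h\to h_*$, we have $u\to u_0$ uniformly, and $\bv$ and $\bv_X$ stay bounded.
\end{lemma}
\begin{proof}
Let $\hat Z=\epsilon^2Z$ and $\Theta=\norm{\eta''}_{\Ho^0}+\norm{\hat Z}_{C^{2+1/2}}$, with norms taken in the variables $(x,p)$ and in each layer. We know that $|\eta|\le|\epsilon|$ and that $Y-p\to0$ in $C^{2+1/2}$. By Landau's inequality,
\[
\norm{\eta'}_{\Ho^0}^2\le C\norm\eta_{\Ho^0}\norm{\eta''}_{\Ho^0}=o(\Theta).
\]
The interior equation $Y_p^2Y_{xx}-2Y_xY_pY_{xp}+(1+Y_x^2)Y_{pp}=0$ and the condition \eqref{e3} therefore give
\[
\Delta\hat Z+\phi\eta''=o(\Theta)\ \text{ in }C^{1/2},\qquad
\hat Z_p|_{0-}-\rho\hat Z_p|_{0+}=-V'(\eta)+o(\Theta)\ \text{ in }\Ho^1 .
\]
Solving the first equation turns the left-hand side of the second into $-n(D)\eta''+o(\Theta)$, where
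\[
n(\xi)=\xi^{-2}\big(\rho\,\xi\coth\xi+\xi\coth h\xi-\alpha_0\big).
\]
This is a positive elliptic symbol of order $-1$, so $n(D):\Ho^0\to\Ho^1$ is an isomorphism. By interpolation, $\norm{V'(\eta)}_{\Ho^1}\le C|\epsilon|^3+o(\Theta)$. Hence $\Theta=O(\epsilon^3)$ and $\eta'=O(\epsilon^2)$. Since $\kappa=|\epsilon|/\sqrt{\beta_0}$, this bounds $\bv$ and $\bv_X$.

The bracket in \eqref{flow} vanishes, which now gives $u_X^2=2W_0(u)+O(\epsilon)$. Thus $u_X=\lambda_0u(1-u)+o(1)$, and $u\to u_0$ locally uniformly. By monotonicity the convergence is uniform.
\end{proof}

\subsection{Verification of the hypotheses}
Let $h$ vary in a small neighborhood of $J$, let $\delta=B$, and fix a small $\gamma>0$. Hypothesis H2 is immediate. For H1 we construct
\[
\eta_a=\eta^h+\sum_{j=1}^NB^j\eta_j .
\]
Suppose that the sum up to order $j-1$ has residual $B^jf_j+O(B^{j+1})$. By \eqref{force}, $\int f_j\eta^h_x\,dx=0$. Let $\eta_j=-\mathcal M^{-1}f_j$. Pairing with $\eta_x^h$ gives $\int\zeta\eta_j\,dx=0$, and so $\A_0\eta_j=-f_j$. This proves H1 by induction. By Lemma \ref{bore}, $\eta_a$ is analytic in $(h,B)$.

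It remains to prove H3. Let $t=\pm\gamma/2$, and write $\norm\cdot_r$ for the norm of $e^{tx}H^r$. Choose a smooth real function $\Pi$ with $\Pi(\xi)+\Pi(-\xi)=1$ and $\Pi(\xi)=1$ for $\xi\ge1$. For real $u\in e^{tx}H^3$ let $v=e^{tx}\Pi(D)e^{-tx}u$, so that $u=v+\bar v$.

The operator $\Pi(D)$ commutes, modulo smoothing operators, with multiplication by functions whose derivatives are all bounded. Also, $G_i$ acts on positive frequencies as $-i\partial_x$, again modulo smoothing operators. So \eqref{lin} gives
\begin{equation}\label{odev}
\beta(bv')'-iav'+\Big(q-\frac i2a'\Big)v=F,\qquad \norm F_1\le C(\norm{\A u}_1+\norm u_0),
\end{equation}
where $a=\rho v_1^2+v_2^2$ is bounded away from zero. Here and below, constants do not depend on $B$.

Let $y=\beta ba^{-3/2}(bv')'$. Multiply \eqref{odev} by $b/a$, differentiate, and use \eqref{odev} again to eliminate $v'$. The result is
\[
y'=i\Big(\frac a{\beta b}+\frac qa\Big)y+O(|v|+|F|+|F'|).
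\]
The large coefficient is purely imaginary. We multiply by $e^{-2tx}\bar y$, take real parts and integrate, and obtain $|t|\norm y_0\le C(\norm v_0+\norm F_1)$. Returning to \eqref{odev} bounds $v'$, and hence
\[
\norm u_1\le C(\norm{\A u}_1+\norm u_0).
\]
On the other hand, \eqref{lin} and \eqref{kernel} show that $\norm{(\A-\A_0)u}_{-1}\le CB\norm u_1$. Lemma \ref{bore} therefore gives
\[
\norm u_0\le C\norm{\mathcal Mu}_{-1}\le C\Big(\norm{\A u}_{-1}+\Big|\int\zeta u\,dx\Big|+B\norm u_1\Big).
\]
For small $B$ these two estimates imply H3.

\subsection{Proof of Theorem \ref{large}}
Choose $K$ larger than the bound in Lemma \ref{smallbore}. We enlarge $J$ so that it contains a point $\hat h$ close to $h_*$. We take $\hat h$ so close that Theorem \ref{discrete} applies, and that the translate of $\eta^{\hat h}$ with $u(0)=1/2$ satisfies \eqref{Kprof} strictly.

Fix $N$ large. Theorem \ref{alt} applies on a rectangle $J'\times(0,2B_J)$, where $J'$ is an open interval containing $J$. Let $\Sigma$ be the set of $(h,B)$ in this rectangle for which there is an exact front $\eta_a+w$ with $w\in\mathcal W$ and $\norm w\le B^{M_0}$. Outside $\Sigma$ the second alternative of Theorem \ref{alt} holds. Since $\eta_a=\eta^h+O(B)$, it gives the waves in Theorem \ref{large}. It remains to show that $\Sigma$ is small.

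Locally, $\Sigma$ is the zero set of an analytic function. To see this, fix a point $(h',B')$ of the rectangle, and let $\mathcal T$ be the first component of $d\F(z_0)^{-1}$ at that point. By \eqref{newton}, for $(h,B)$ near $(h',B')$ the map $w\mapsto w-\mathcal T\E(\eta_a+w)$ is a contraction of the ball of radius $2(B')^{M_0}$ in $\mathcal W$. Its fixed point $w(h,B)$ is analytic and has norm less than $B^{M_0}$. Every exact front in the ball is a fixed point. So near $(h',B')$ the set $\Sigma$ is given by $\E(\eta_a+w(h,B))=0$. Consequently, each horizontal or vertical segment across the rectangle either lies in $\Sigma$ or meets it in a set with no accumulation point in the segment.

Suppose that $(\hat h,B)\in\Sigma$ and that $B$ is small. Then a translate of the exact front is a $K$-profile with $u(0)=1/2$, so $\alpha_*B\in T_\epsilon$. By Theorem \ref{discrete} there is therefore a $\hat B$ with $(\hat h,\hat B)\notin\Sigma$. It follows that
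\[
J_0=\{h\in J:(h,\hat B)\in\Sigma\}
\]
is finite. For $h\in J\setminus J_0$, the segment $\{h\}\times(0,2B_J)$ is not contained in $\Sigma$. Hence the values $B\in(0,B_J)$ with $(h,B)\in\Sigma$ can accumulate only at $0$.\qed

\begin{appendices}
\section{The fourth-order equation}\label{ode}
The reduction of order used below is a standard device for monotone solutions of such equations; see \cite{PT}.

\begin{lemma}\label{odelemma}
Fix $\nu\in\R$. The set of $P\in\R$ for which \eqref{fourth} has an orbit tending exponentially to $0$ at $-\infty$ and to $1$ at $+\infty$ has no accumulation point.
\end{lemma}
\begin{proof}
An orbit which tends to either equilibrium satisfies
\begin{equation}\label{energy}
c_4\Big(u'u'''-\frac12u''^2\Big)+\frac12(P-\nu u)u'^2=W_0(u)\ge0 .
\end{equation}
At a zero of $u'$ this forces $u''=0$ and $u\in\{0,1\}$. Then $u'''\ne0$, unless $u$ is constant. So $u'$ never changes sign, and a connecting orbit is increasing.

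At each of the two equilibria the linearization has one positive, one negative and two imaginary eigenvalues. The orbits which leave $0$ exponentially therefore form a one-dimensional manifold, which depends analytically on $P$. The same is true of the orbits which approach $1$ exponentially. Consider the branch of each manifold on which $0<u<1$ and $u'>0$. As a function of $u$, the quantity $w=(u')^{3/2}$ satisfies
\[
\frac23c_4w_{uu}=W_0(u)w^{-5/3}-\frac12(P-\nu u)w^{-1/3}.
\]
Let $e=\frac13c_4w_u^2+\frac32W_0(u)w^{-2/3}$. Then
\[
e_u=\frac32W_0'(u)w^{-2/3}-\frac12(P-\nu u)w^{-1/3}w_u ,
\]
so $|e_u|\le Ce$ on compact subintervals of $(0,1)$. Thus $w$ neither vanishes nor blows up there. For every real $P$, both branches therefore cross the hyperplane $u=1/2$, and they do so transversally.

The difference of the two crossing points is an analytic function of $P\in\R$. It vanishes exactly when a connecting orbit exists. For such an orbit, integration of \eqref{energy} gives
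\[
-\frac32c_4\int u''^2+\frac12\int(P-\nu u)u'^2=\int W_0(u)>0,
\]
which is impossible when $P\le-|\nu|$. So the analytic function is not identically zero, and its zeros are isolated.
\end{proof}
\end{appendices}

\end{document}
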